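\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Aut}{\operatorname{Aut}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Recurrent Fatou components]{Recurrent Fatou components of entire maps and of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arosio, Benini, Forn{\ae}ss and Peters showed that an invariant recurrent Fatou component of an automorphism of $\C^2$ with constant Jacobian retracts onto a closed submanifold which attracts all of its orbits. We prove this for every holomorphic self-map of $\C^n$, and we characterize the dynamical systems which arise on the submanifold.

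For transcendental H\'enon maps we determine exactly which cases of their classification occur. We prove that the periodic points of each period are isolated, so that a one-dimensional limit manifold is always a rotation disk or annulus. For every Jacobian $0<|\delta|<1$ we construct H\'enon maps, both transcendental and polynomial, with attracting Herman rings.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study what can be said about an invariant Fatou component $\Omega$ of an entire map $F$ when a single orbit is known to accumulate inside $\Omega$. Such components are called \emph{recurrent}. The motivating examples are the H\'enon maps
$$
F(z,w)=(f(z)-\delta w,z),
$$
where $\delta\neq0$ and $f$ is a non-affine entire function.

For polynomial $f$ the recurrent components were described by Bedford and Smillie \cite{BS} and by Forn{\ae}ss and Sibony \cite{FS95}. Arosio, Benini, Forn{\ae}ss and Peters \cite[Section 4]{ABFP} treated all automorphisms of $\C^2$ with constant Jacobian. They proved that $\Omega$ retracts onto a closed submanifold $\Sigma$, the \emph{limit manifold}, to which all orbits converge. If $\Sigma$ is a curve, their theorem leaves six possibilities: either $F|_\Sigma$ has finite order, or it is an irrational rotation of $\D$, of an annulus, of $\D^*$, of $\C^*$ or of $\C$. This raises two questions. For which maps does the limit manifold exist, and which possibilities occur for H\'enon maps?

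We answer the first question in Section \ref{sec:recurrent}. The retraction and the limit manifold exist for \emph{every} holomorphic map $F\colon\C^n\to\C^n$, with no assumption on the dimension, the Jacobian or the rank, and all orbits in $\Omega$ converge to $\Sigma$ exponentially fast (Theorem \ref{thm:main}). The pairs $(\Sigma,F|_\Sigma)$ so obtained are precisely the automorphisms of connected Stein manifolds which generate a relatively compact group. The closest earlier result in this generality is due to Forn{\ae}ss and Sibony \cite{FS98}, see also \cite{BP}. For maps of generic rank $n$ they found a closed submanifold of $\Omega$ on which $F$ acts as an automorphism. As far as we know, it was not known to attract all of $\Omega$. The difficulty is that $\Omega$ need not be taut, so a limit of the iterates might send part of $\Omega$ to $\partial\Omega$. In \cite{ABFP} this is excluded because the constant Jacobian forces contraction in the normal direction. We obtain this contraction by showing that a normal Lyapunov exponent, which is plurisubharmonic, would otherwise have to jump. The last step is a relative of the plurisubharmonic method which \cite{ABFP} applies to Baker and wandering domains.

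On the second question, Boc Thaler \cite{BT} recently excluded irrational rotations of $\D^*$, $\C^*$ and $\C$ for all finite compositions of H\'enon maps. The finite order case depends on whether $\Fix(F^k)$ is always discrete. This holds for polynomial maps \cite{FM}. For a transcendental H\'enon map it was proved in \cite{ABFP} when $k\le2$ or when $f$ has order less than $\frac12$. In \cite{BT} it is shown that a curve of periodic points would be hyperbolic and without punctures. Both papers leave the general case open. We settle it in Section \ref{sec:invariant} by a harmonic measure argument (Theorem \ref{thm:discrete}). The same idea shows that $\Sigma$ is Kobayashi hyperbolic, also when it has dimension two, and gives another proof of Boc Thaler's exclusions.

Only the disk and the annulus remain (Theorem \ref{thm:henon}). Disks are supplied by Siegel's theorem. Annuli, or \emph{attracting Herman rings}, were found by Krikorian \cite{Kr} for quadratic H\'enon maps with $|\delta|$ close to $1$. In Section \ref{sec:herman} we construct them for every $0<|\delta|<1$ and every Diophantine rotation number, with $f$ either transcendental or polynomial (Theorem \ref{thm:herman}). Hence the list cannot be shortened for any dissipative Jacobian.

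Two questions are not answered here. For automorphisms of $\C^n$ we identify $\Omega$ with the normal bundle of $\Sigma$ in codimension one, but we do not determine its complex structure when $1\le\dim\Sigma\le n-2$. Nor do we decide whether $\D^*$ and $\C^*$ occur for other automorphisms of $\C^2$ with constant Jacobian, see \cite{BT}.

\section{The Fatou set and bounded orbits}

Let $F\colon\C^n\to\C^n$ be holomorphic. As in \cite{ABFP}, the \emph{Fatou set} is the set where the iterates are locally a normal family of maps to $\mathbb P^n$. The one-point compactification would give the same recurrent components, with the same proofs.

\begin{defn}
A Fatou component $\Omega$ is \emph{invariant} if $F(\Omega)\subset\Omega$, and \emph{recurrent} if the orbit of some point of $\Omega$ accumulates at a point of $\Omega$. A \emph{limit map} is a locally uniform limit on $\Omega$ of a sequence $F^{k_i}$ with $k_i\to\infty$. We denote by $U$ the open set of points near which the iterates are uniformly bounded.
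\end{defn}

By Hurwitz's theorem, a limit map which meets the hyperplane at infinity takes all its values there. Hence the connected components of $U$ are exactly the Fatou components which contain a point with bounded orbit. The next lemma, whose proof is a classical argument of Gottschalk, shows that invariant recurrent components are among them.

\begin{lemma}\label{lem:return}
Let $\Omega$ be an invariant Fatou component. If the orbit of $z\in\Omega$ accumulates at $w\in\Omega$, then the orbit of $w$ is relatively compact in $\Omega$.
\end{lemma}
\begin{proof}
Let $Y$ be the set of accumulation points in $\Omega$ of the orbit of $z$, so that $F(Y)\subset Y$. Let $B\Subset\Omega$ be a ball centered at $w$, and let $K=Y\cap\overline B$. Given $q\in K$ and $\epsilon>0$, equicontinuity at $q$ yields $k$ such that $F^{j+k}(z)$ and $F^j(q)$ are $\epsilon$-close in $\mathbb P^n$ for all $j\geq 0$. Hence $F^j(q)\in B$ for some $j\ge1$. Since $K$ is compact, we can take $j\le N$ with $N$ independent of $q$. The orbit of $w$ therefore stays in $\bigcup_{j<N}F^j(K)$.
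\end{proof}

We will use two criteria for a point to lie in $U$. The first is well known, compare \cite{FS98,BT}.

\begin{lemma}\label{lem:hull}
The polynomial hull of a compact set $K\subset U$ is contained in $U$. In particular the components of $U$ are Stein, and a closed analytic disk with boundary in $U$ lies in $U$.
\end{lemma}
\begin{proof}
For small $\epsilon$ the entire maps $F^k(\cdot+v)$, with $k\geq 0$ and $\|v\|\le\epsilon$, are uniformly bounded on $K$, and hence on its hull.
\end{proof}

\begin{lemma}\label{lem:normal}
Let $\tau$ be a continuous self-map of a compact metric space $P$, and let $0\le r<n$. Let $\varphi_p\colon\B^r\to\C^n$ be holomorphic maps depending continuously on $p\in P$, such that $d\varphi_p(0)$ is injective and $F\circ\varphi_p=\varphi_{\tau(p)}$. If
$$
\sup_{p\in P}\big\|{\textstyle\bigwedge^{r+1}}dF^k(\varphi_p(0))\big\|\longrightarrow0\qquad(k\to\infty),
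$$
then $\varphi_p(0)\in U$ for all $p$.
\end{lemma}
\begin{proof}
Let $\Phi_p(t,v)=\varphi_p(t)+v$, where $v$ is orthogonal to the image of $d\varphi_p(0)$. By compactness the maps $\Phi_p$ are charts on a ball of fixed radius, with uniform bounds on them and on their inverses. Write
$$
(t',v')=\Phi_{\tau^m(p)}^{-1}\circ F^m\circ\Phi_p(t,v).
$$
This map sends $(t,0)$ to $(t,0)$. Its differential at the origin is thus block triangular, with diagonal blocks $\mathrm{Id}$ and $Q=\partial v'/\partial v$, and its $(r+1)$-st exterior power has norm at least $\|Q\|$. We may therefore fix $m$ such that $\|Q\|\le\frac14$ for all $p$. There are $\eta>0$ and $C\ge1$, independent of $p$, such that
$$
\|v'\|\le\tfrac12\|v\|,\qquad\|t'-t\|\le C\|v\|\qquad\text{for }\|t\|,\|v\|\le\eta.
$$
The condition $\|t\|+2C\|v\|\le\eta$ is thus preserved by $F^m$, and the orbits of the points which satisfy it are uniformly bounded.
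\end{proof}

\section{Invariant subsets of H\'enon maps}\label{sec:invariant}

In this section $F$ is a \emph{composition of H\'enon maps}, that is,
$$
F=H_m\circ\dots\circ H_1,\qquad H_j(z,w)=(f_j(z)-\delta_jw,z),
$$
where $\delta_j\ne0$ and each $f_j$ is entire and not affine. We extend $f_j$ and $\delta_j$ periodically to all $j\in\Z$. Starting from $p=(z_1,z_0)$, the relations
\begin{equation}\label{eq:recursion}
z_{j+1}+\delta_jz_{j-1}=f_j(z_j)
\end{equation}
define entire functions $z_j(p)$ for $j\in\Z$, and $F^k=(z_{km+1},z_{km})$. Both results of this section come from the fact that the coordinates of a bounded orbit omit a long slit.

\begin{lemma}\label{lem:slit}
There are $A,R_0\ge1$ with the following property. For all $R\ge R_0$ and $j\in\Z$ there is a simple polygonal arc $\sigma_j$, which joins a point of modulus $A\sqrt R$ to the circle $|z|=R$ inside $D(0,R)$, such that
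$$
\sup_{i\in\Z}|z_i(p)|\le R\quad\Longrightarrow\quad z_j(p)\notin\sigma_j.
$$
\end{lemma}
\begin{proof}
Let $C=1+\max|\delta_j|$. By \eqref{eq:recursion} the assumption on $p$ gives $|f_j(z_j(p))|\le CR$. Since no $f_j$ is affine, the Cauchy estimates give $c>0$ with $\max_{|z|=r}|f_j|\ge cr^2$ for $r\ge1$. If $cA^2>C$, the open set $\{|f_j|>CR\}$ contains a point of modulus $A\sqrt R$. Its components are unbounded by the maximum principle, so it contains the required arc once $R>A^2$.
\end{proof}

\subsection{Periodic points}

\begin{thm}\label{thm:discrete}
If $F$ is a composition of H\'enon maps, then $\Fix(F^k)$ is discrete for every $k\ge1$.
\end{thm}
\begin{proof}
Since $F^k$ is again such a composition, we may take $k=1$. Suppose that $\Fix(F)$ has an irreducible component $V$ of positive dimension. On $V$ the sequence $(z_j)$ has period $m$. For $R\ge R_0$ let $\omega_j$ be the harmonic measure of the circle $|z|=R$ in the domain $D(0,R)\setminus\sigma_j$. It extends continuously, with value $1$, to the points of this circle outside $\sigma_j$. By Lemma \ref{lem:slit} the function
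$$
u_R=\sum_{j=1}^m\omega_j\circ z_j
$$
is defined and continuous on the compact set $V_R=V\cap\{\max_j|z_j|\le R\}$. It is at least $1$ where $\max_j|z_j|=R$, and it is pluriharmonic near all other points of $V_R$. If its minimum were less than $1$, the minimum principle would show that the set of minimum points is both compact and open in $V$. This is impossible, so $u_R\ge1$ on $V_R$.

Recall Beurling's estimate \cite[Section III.9]{GM}: if an arc $\sigma$ joins $|z|=r$ to $|z|=R>r$, then the harmonic measure of the outer circle in $D(0,R)\setminus\sigma$ is at most $C\sqrt{r/R}$ at points of modulus at most $r$, where $C$ is an absolute constant. Taking $r=A\sqrt R$ and a fixed $p\in V$, we get $u_R(p)=O(R^{-1/4})$ as $R\to\infty$, a contradiction.
\end{proof}

\subsection{Submanifolds of bounded orbits}

Let $M(p)=R_0+\sup_{j\in\Z}|z_j(p)|$. This is finite exactly when the full orbit of $p$ is bounded.

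\begin{prop}\label{prop:schottky}
There is a constant $C$, depending only on $F$, such that if $h\colon\D\to\C^2$ is holomorphic and $M\circ h$ is locally bounded, then
$$
M(h(t))\le C\,M(h(0))\qquad\text{for }|t|\le\tfrac12.
$$
\end{prop}
\begin{proof}
Let $R(r)=\sup_{|t|\le r}M(h(t))$ for $r<1$. By Lemma \ref{lem:slit} with $R=R(r)$, the function $u=z_j\circ h$ maps $D(0,r)$ into a simply connected domain which omits a point $a$ of modulus $A\sqrt{R(r)}$. Koebe's theorem and the Schwarz lemma give
$$
|u(t)-a|\le\Big(\frac{r+|t|}{r-|t|}\Big)^2|u(0)-a|.
$$
Hence $R(r')\le C_1(R(0)+\sqrt{R(r)})/(r-r')^2$ for $r'<r$, where $C_1$ depends only on $A$. Since $R(0)\ge1$, the function $\ell(r)=\log(R(r)/R(0))\geq 0$ satisfies
$$
\ell(r')\le\tfrac12\ell(r)+\log\frac{2C_1}{(r-r')^2}.
$$
We iterate this along the radii $r_i=\frac34-2^{-i-2}$. As $\ell(\frac34)<\infty$, we obtain $\ell(\frac12)\le\sum_{i\ge0}2^{-i}\log(2C_14^{i+3})$.
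\end{proof}

\begin{corollary}\label{cor:hyperbolic}
Let $\Sigma\subset\C^2$ be a locally closed complex submanifold on which the family $(F^k)_{k\in\Z}$ is locally uniformly bounded. Then $\Sigma$ is Kobayashi hyperbolic, and every holomorphic map $\D^*\to\Sigma$ extends to a holomorphic map $\D\to\C^2$.
\end{corollary}
\begin{proof}
The function $M$ is locally bounded on $\Sigma$. By the proposition every holomorphic $h\colon\D\to\Sigma$ satisfies $\|h'(0)\|\le C'M(h(0))$. So the Kobayashi metric is locally bounded below, and $\Sigma$ is hyperbolic.

Given $h\colon\D^*\to\Sigma$, we apply the proposition to its compositions with the universal coverings $\D\to\D^*$. It follows that $M\circ h$ changes by a factor at most $C$ between points at Poincar\'e distance at most $\log3$. The distance from a small $t$ to the circle $|t|=1/e$ is $\log\log(1/|t|)$. Thus $\|h(t)\|$ is bounded by a power of $\log(1/|t|)$, and the singularity is removable.
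\end{proof}

\section{Classification of recurrent components}\label{sec:recurrent}

We return to arbitrary entire maps.

\begin{thm}\label{thm:main}
Let $F\colon\C^n\to\C^n$ be holomorphic, and let $\Omega$ be an invariant recurrent Fatou component. There is a holomorphic retraction $\rho$ of $\Omega$ onto a closed connected Stein submanifold $\Sigma\subset\Omega$ with the following properties.
\begin{enumerate}
\item The map $F|_\Sigma$ is an automorphism of $\Sigma$, and the closure $G$ of its iterates is a compact abelian subgroup of $\Aut(\Sigma)$. The limit maps on $\Omega$ are exactly the maps $g\circ\rho$ with $g\in G$.
\item On each compact subset of $\Omega$ the difference $F^k-F^k\circ\rho$ tends to zero exponentially fast. In particular every orbit is relatively compact in $\Omega$ and converges to $\Sigma$.
\item If $F$ is an automorphism and $\dim\Sigma=n-1$, then $\Omega$ is biholomorphic to the line bundle $N=\ker d\rho|_\Sigma$ over $\Sigma$, by a map which conjugates $F$ to $dF|_N$.
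\end{enumerate}
Conversely, every automorphism of a connected Stein manifold which generates a relatively compact group of automorphisms is conjugate to $F|_\Sigma$ for some $n$, $F$ and $\Omega$.
\end{thm}

\subsection{The group of limit maps}

By Lemma \ref{lem:return}, $\Omega$ is a component of $U$, so $U\cap\overline\Omega=\Omega$. The limit maps form a compact set $\Gamma$ of holomorphic maps from $\Omega$ to $\overline\Omega\subset\C^n$. Let
$$
\Omega_0=\{x\in\Omega: g(x)\in\Omega\text{ for all }g\in\Gamma\}
$$
be the set of points whose orbit is relatively compact in $\Omega$. It is nonempty by Lemma \ref{lem:return} and open by equicontinuity. It is mapped into itself by $F$ and by every $g\in\Gamma$. Our main task is to prove that $\Omega_0=\Omega$.

We first adapt the construction of Bedford and Abate for taut manifolds, see \cite{Ab}. If $F^{k_i}\to g$ and $F^{l_i}\to h$, then $F^{k_i+l_i}\to g\circ h=h\circ g$ on $\Omega_0$. By Vitali's theorem this sequence converges on all of $\Omega$, to a limit map which we denote by $gh$. This product is associative, commutative and continuous, as one checks on $\Omega_0$. After passing to subsequences and reindexing we may assume that $l_i-k_i\to\infty$ and that $F^{l_i-k_i}$ converges to some $u\in\Gamma$. Then $ug=h$. Hence $\Gamma$ is a compact abelian group.

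Let $\rho$ be its identity element and let $a=F\circ\rho=\rho\circ F\in\Gamma$. Powers of $a$ will always be taken in $\Gamma$. By the identity principle
\begin{equation}\label{eq:translation}
a^kg=F^k\circ g\quad\text{on }\Omega,\qquad k\ge0,\ g\in\Gamma.
\end{equation}
If $F^{k_i}\to g$, then $a^{k_i}\to g\rho=g$. Thus the positive powers of $a$ are dense, and translation by $a$ is uniquely ergodic on $\Gamma$. We write $dg$ for the Haar probability measure.

The restriction of $\rho$ to $\Omega_0$ is a holomorphic retraction. By Cartan's theorem \cite{Ca}, its image $\Sigma_0$ is a closed submanifold of $\Omega_0$, near which $\rho$ is a submersion onto $\Sigma_0$. Since $\Omega$ is connected, $\Sigma_0$ has pure dimension
$$
r=\max_{x\in\Omega}\operatorname{rk}d\rho(x).
$$
The group $\Gamma$ acts on $\Sigma_0$ by biholomorphisms. If $r=n$, then $\rho$ is the identity on $\Omega$, and Lemma \ref{lem:return} with $z=w$ gives $\Omega_0=\Omega$. Until the end of the proof of Proposition \ref{prop:all} we assume that $r<n$.

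\begin{lemma}\label{lem:kernel}
For each $x\in\Omega$, the differentials at $x$ of all $g\in\Gamma$ have the same kernel.
\end{lemma}
\begin{proof}
By \eqref{eq:translation}, the kernel for $g$ is contained in the kernel for each $a^kg$. These maps are dense in $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:exp}
For every compact $K\subset\Omega$ there are $C>0$ and $0<\beta<1$ such that
$$
\|F^k-a^k\|_K+\|dF^k-d(a^k)\|_K\le C\beta^k,\qquad k\ge0.
$$
\end{lemma}
\begin{proof}
We have seen that $F^k-a^k\to0$ locally uniformly. Let $B\subset\Omega_0$ be a closed ball. The set $\bigcup_{g\in\Gamma}g(B)\subset\Sigma_0$ is compact, so for small $\eta$ its closed $\eta$-neighborhood lies in $\Omega_0$. Choose $m\geq1$ with $\|d(F^m-\rho)\|\le\frac12$ on this neighborhood. For $x\in B$ put $x_k=F^k(x)$ and $y_k=a^k(x)$. Then $\rho(x_k)=y_k=\rho(y_k)$, and so
$$
x_{k+m}-y_{k+m}=(F^m-\rho)(x_k)-(F^m-\rho)(y_k).
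$$
For large $k$ we have $\|x_k-y_k\|\le\eta$ for all $x\in B$, and therefore $\|x_{k+m}-y_{k+m}\|\le\frac12\|x_k-y_k\|$. This gives exponential decay on $B$.

The maps $F^k-a^k$ are locally uniformly bounded on $\Omega$. The three circles theorem, applied along chains of balls, thus gives exponential decay on every compact subset. The Cauchy estimates give the same for the derivatives.
\end{proof}

\subsection{The normal Lyapunov exponent}

Write $\Lambda_k(y)=\bigwedge^{r+1}dF^k(y)$, and for $x\in\Omega$ define
$$
L(x)=\inf_{k\ge1}\frac1k\int_\Gamma\log\|\Lambda_k(g(x))\|\,dg\in[-\infty,\infty).
$$
By \eqref{eq:translation} the integrals are subadditive in $k$, so the infimum is a decreasing limit along the powers of $2$. Hence $L$ is plurisubharmonic on $\Omega$, where we allow $L\equiv-\infty$. For $x\in\Omega_0$ and $g\in\Gamma$ we have $L(g(x))=L(x)$. The next lemma is the usual uniform upper bound over a uniquely ergodic system, compare \cite{Fu}.

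\begin{lemma}\label{lem:upper}
Let $x\in\Omega$ and $\ell>L(x)$. There is $C$ such that $\|\Lambda_k(y)\|\le Ce^{\ell k}$ for all $k\geq0$ and all $y$ in the closure $X\subset\C^n$ of the orbit of $x$.
\end{lemma}
\begin{proof}
Choose $m$ and $T$ such that the continuous function $\psi=\max(\log\|\Lambda_m\|,-T)$ satisfies $\int\psi(g(x))\,dg<m\ell$. Cut an orbit segment into blocks of length $m$ in the $m$ possible ways, and add the resulting inequalities. This gives, uniformly in $y\in X$ and $k$,
$$
m\log\|\Lambda_k(y)\|\le\sum_{i<k}\psi(F^i(y))+O(1).
$$
The set $X$ consists of the points $F^j(x)$ and $g(x)$. By unique ergodicity, and because $F^j(x)-a^j(x)\to0$, the averages $\frac1k\sum_{i<k}\psi\circ F^i$ converge to $\int\psi(g(x))\,dg$ uniformly on $X$.
\end{proof}

We now prove a negative upper bound for $L$ on $\Omega_0$ which does not deteriorate near $\partial\Omega_0\cap\Omega$. For this we compare the derivatives along the orbits of $x$ and $\rho(x)$, in the spirit of Ruelle's perturbation theorem \cite{Ru}. As the matrices need not be invertible, we argue directly, using the following result of Karlsson and Margulis \cite[Proposition 4.2]{KM}.

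\begin{thm}\label{thm:KM}
Let $T$ be an ergodic transformation of a probability space. Let $u_0=0,u_1,u_2,\dots$ be integrable functions such that $u_{k+l}\le u_k+u_l\circ T^k$ and $\ell=\inf_{k\geq1}\frac1k\int u_k>-\infty$. Then for almost every $\omega$ and every $\epsilon>0$ there are $i_0$ and infinitely many $k$ such that
$$
u_k(\omega)-u_{k-i}(T^i\omega)\ge(\ell-\epsilon)i\qquad\text{for all }i_0\le i\le k.
$$
\end{thm}

\begin{prop}\label{prop:gap}
Let $K$ and $\beta$ be as in Lemma \ref{lem:exp}. Then $L\le\log\beta$ on $\Omega_0\cap\operatorname{int}K$.
\end{prop}
\begin{proof}
Call $p\in\Sigma_0$ \emph{typical} if $L(p)=-\infty$, or if for every $\epsilon>0$ there are $i_0$ and infinitely many $k$ such that
\begin{equation}\label{eq:typical}
\|\Lambda_{k-i}(F^i(p))\|\le e^{-(L(p)-\epsilon)i}\,\|\Lambda_k(p)\|\qquad\text{for all }i_0\le i\le k.
\end{equation}
This is a Borel condition. For each $p\in\Sigma_0$, Theorem \ref{thm:KM} shows that $g(p)$ is typical for almost every $g$. By Fubini's theorem there is a $g$ such that $g(p)$ is typical for almost every $p$, with respect to the volume of $\Sigma_0$. Since $g$ is a biholomorphism of $\Sigma_0$, almost every point of $\Sigma_0$ is typical.

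The map $\rho\colon\Omega_0\to\Sigma_0$ is a submersion outside an analytic set of measure zero. Hence for almost every $x\in\Omega_0\cap\operatorname{int}K$ the point $p=\rho(x)$ is typical, and moreover every iterate of $F$ attains its maximal rank at $x$. By the sub-mean value inequality it suffices to treat such $x$. We may assume that $\ell=L(x)=L(p)$ is finite. Put
$$
A(i,k)=\Lambda_{k-i}(F^i(p)),\qquad A'(i,k)=\Lambda_{k-i}(F^i(x)).
$$
We will bound $A'(j,k)$ from both sides, for a suitable fixed $j$.

\emph{Lower bound.} Take $\epsilon>0$ with $\beta e^{2\epsilon}<1$, let $k$ satisfy \eqref{eq:typical}, and let $i_0\le j<k$. We have the telescoping identity
$$
A(j,k)-A'(j,k)=\sum_{i=j}^{k-1}A(i+1,k)\,\big[A(i,i+1)-A'(i,i+1)\big]\,A'(j,i).
$$
By \eqref{eq:typical} and Lemma \ref{lem:upper}, the first factor has norm at most
$$
Ce^{-(\ell-\epsilon)i}\|A(0,k)\|\le C'e^{-(\ell-\epsilon)i}e^{(\ell+\epsilon)j}\|A(j,k)\|.
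$$
The second factor is $O(\beta^i)$ by Lemma \ref{lem:exp}, and the third is $O(e^{(\ell+\epsilon)(i-j)})$ by Lemma \ref{lem:upper}. The constants do not depend on $i,j,k$. Therefore
$$
\|A(j,k)-A'(j,k)\|\le C''\|A(j,k)\|\sum_{i\ge j}(\beta e^{2\epsilon})^i.
$$
Fix $j$ so large that the right side is at most $\frac12\|A(j,k)\|$. The case $i=k$ of \eqref{eq:typical} says that $\|A(0,k)\|\ge e^{(\ell-\epsilon)k}$. So there is $c>0$ such that, for infinitely many $k$,
$$
\|A'(j,k)\|\ge\tfrac12\|A(j,k)\|\ge c\,e^{(\ell-\epsilon)k}.
$$

\emph{Upper bound.} The maximal rank of $F^k$ is non-increasing in $k$, hence constant for $k\ge k_0$. The image of $dF^{k_0+j}(x)$ is contained in that of $dF^{k_0}(F^j(x))$, and by the choice of $x$ the two coincide. So there is a matrix $S$ with $dF^{k_0}(F^j(x))=dF^{k_0+j}(x)S$. By the chain rule
$$
dF^{k-j}(F^j(x))=dF^k(x)S\qquad\text{for all }k\ge k_0+j.
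$$
Since $a^k$ has rank at most $r$, Lemma \ref{lem:exp} gives $\Lambda_k(x)=O(\beta^k)$. Thus $A'(j,k)=O(\beta^k)$.

The two bounds give $\ell-\epsilon\le\log\beta$, and $\epsilon$ is arbitrarily small.
\end{proof}

\subsection{The limit manifold}

\begin{prop}\label{prop:all}
We have $\Omega_0=\Omega$.
\end{prop}
\begin{proof}
Let $Z\subset\Omega$ be the proper analytic subset where $\rho$ has rank less than $r$. Suppose that $\Omega\setminus Z\not\subset\Omega_0$. Since $\Omega\setminus Z$ is connected and meets the open set $\Omega_0$, it contains a real segment $[y,x]$ with $[y,x)\subset\Omega_0$ and $x\notin\Omega_0$. Proposition \ref{prop:gap}, applied to a compact neighborhood of this segment, gives $L\le\log\beta<0$ on $[y,x)$. A segment in the plane is not thin at its endpoints \cite[Theorem 3.8.3]{Ra}. Restricting $L$ to the complex line through $x$ and $y$, we thus get $L(x)\le\log\beta$. By Lemma \ref{lem:upper}, $\Lambda_k(g(x))\to0$ uniformly in $g\in\Gamma$.

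Let $\iota\colon\C^r\to\C^n$ be a linear map of small norm whose image is a complement of $\ker d\rho(x)$. By \eqref{eq:translation} and Lemma \ref{lem:kernel}, we can apply Lemma \ref{lem:normal} with $P=\Gamma$, $\tau(g)=ag$ and $\varphi_g(t)=g(x+\iota(t))$. It gives $g(x)\in U\cap\overline\Omega=\Omega$ for all $g$. This means that $x\in\Omega_0$, a contradiction.

Hence $\Omega\setminus Z\subset\Omega_0$. A point $x\in Z$ is the center of a closed affine disk $\Delta\subset\Omega$ whose boundary avoids $Z$. For every $g\in\Gamma$ we have $g(\partial\Delta)\subset\Omega$, and so $g(x)\in\Omega$ by Lemma \ref{lem:hull}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We now know that $\rho$ retracts $\Omega$ onto the closed connected submanifold $\Sigma=\Sigma_0$, which is Stein by Lemma \ref{lem:hull}. Every $g\in\Gamma$ equals $g|_\Sigma\circ\rho$. So restriction identifies $\Gamma$ with a compact subgroup $G$ of $\Aut(\Sigma)$, in which the iterates of $a|_\Sigma=F|_\Sigma$ are dense. This proves (1). Statement (2) is Lemma \ref{lem:exp} if $r<n$, and is trivial if $r=n$.

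For (3) we use the method of Koenigs. Here $F$ is an automorphism of $\Omega$, and $D=dF|_N$ is an automorphism of $N$. Define $\pi\colon\Omega\to N$ by
$$
\pi(x)=(\mathrm{Id}-d\rho(p))(x-p)\in N_p,\qquad p=\rho(x).
$$
It identifies $\Sigma$ with the zero section and has invertible differential along $\Sigma$, so it is biholomorphic near $\Sigma$. Since the fibers have dimension one, near $\Sigma$ we have $\pi\circ F=c\cdot(D\circ\pi)$, where $c$ is a holomorphic function equal to $1$ on $\Sigma$. On a compact subset of $\Omega$ and for large $k$, the maps $\Psi_k=D^{-k}\circ\pi\circ F^k$ therefore satisfy $\Psi_{k+1}=(c\circ F^k)\Psi_k$. By (2) they converge to a holomorphic map $\Psi\colon\Omega\to N$ with $\Psi\circ F=D\circ\Psi$.

The map $\Psi$ preserves the fibers and agrees with $\pi$ to first order along $\Sigma$. So it maps a neighborhood $V$ of $\Sigma$ biholomorphically onto a neighborhood $V'$ of the zero section. Every $F$-orbit in $\Omega$ eventually stays in $V$, and by Lemma \ref{lem:kernel} every $D$-orbit eventually stays in $V'$. Hence $\Psi$ is bijective.

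For the converse, let $X$ be a connected Stein manifold of dimension $r$, and let $\phi\in\Aut(X)$ generate a group with compact closure $P$. Embed $X$ as a closed submanifold of $\C^n$ with $n>r$. Let $\chi$ be a holomorphic retraction of a neighborhood onto $X$, as given by the Docquier--Grauert theorem. By Cartan's Theorem B there is an entire map $F$ which agrees with $\phi\circ\chi$ to first order along $X$, and whose differential is invertible at some point outside $X$. Along $X$ the rank of $F$ is $r$. So Lemma \ref{lem:normal}, applied to the compositions of a local parametrization of $X$ with the elements of $P$, shows that $X$ lies in a component $\Omega$ of $U$.

If $x\in\Omega$ is not critical, then $F$ is open at $x$ and so $F(x)\in U$. The same follows for critical points from Lemma \ref{lem:hull}, using a disk through $x$ whose boundary avoids the critical set. Since $F(X)=X$, the component $\Omega$ is invariant and recurrent. The map $\rho|_X$ is an idempotent element of $P$, so $X\subset\Sigma$. Moreover $\rho$ has rank at most $r$ along $X$, so $\dim\Sigma=r$. As $X$ is closed and $\Sigma$ is connected, $\Sigma=X$.
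\end{proof}

\begin{remark}
Line bundles on open Riemann surfaces are trivial. So for any automorphism of $\C^2$ with $\dim\Sigma=1$, whatever its Jacobian, we get $\Omega\cong\Sigma\times\C$, and $F$ takes the form $(z,w)\mapsto(F|_\Sigma(z),b(z)w)$ with $b$ holomorphic and nowhere zero.
\end{remark}

\subsection{H\'enon maps}

By an annulus we always mean a round annulus of finite modulus.

\begin{thm}\label{thm:henon}
Let $F$ be a composition of H\'enon maps with Jacobian $\delta$, and let $\Omega$ be an invariant recurrent Fatou component. Exactly one of the following holds.
\begin{enumerate}
\item $|\delta|<1$, and $\Omega\cong\C^2$ is the basin of an attracting fixed point.
\item $|\delta|<1$, and $F|_\Omega$ is conjugate to the map $(t,w)\mapsto(\lambda t,\delta\lambda^{-1}w)$ on $A\times\C$. Here $A$ is the disk or an annulus, $|\lambda|=1$, and $\lambda$ is not a root of unity.
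\item $|\delta|=1$, the domain $\Omega$ is Kobayashi hyperbolic, and the iterates of $F$ are dense in an infinite compact subgroup of $\Aut(\Omega)$.
\end{enumerate}
\end{thm}
\begin{proof}
Since $\det dF^k=\delta^k$, we have $|\delta|\le1$, with equality exactly when $\Sigma=\Omega$. If $\Sigma$ is a point, it is an attracting fixed point, and its basin is biholomorphic to $\C^2$ by \cite{RR}. Otherwise $F|_\Sigma$ has infinite order by Theorem \ref{thm:discrete}. Since $G$ is compact, Corollary \ref{cor:hyperbolic} applies to $\Sigma$. This gives (3) when $\dim\Sigma=2$.

Let $\dim\Sigma=1$. Then $\Sigma$ is a hyperbolic Riemann surface whose automorphism group is not discrete, so it is $\D$, $\D^*$ or an annulus \cite[Section V.4]{FK}. A biholomorphism $h\colon\D^*\to\Sigma$ would extend over $0$ by Corollary \ref{cor:hyperbolic}. As in \cite{BT}, Lemma \ref{lem:hull} then gives $h(0)\in\Omega$, which is impossible because $h$ is proper as a map to $\Omega$. So there is a biholomorphism $h\colon A\to\Sigma$ with $F(h(t))=h(\lambda t)$, where $A$ and $\lambda$ are as in (2). In the coordinate $w=\det(h'(t),v)$ on $N_{h(t)}$, the map $dF$ is multiplication by $\delta\lambda^{-1}$. Theorem \ref{thm:main}(3) completes the proof.
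\end{proof}

\section{Attracting Herman rings}\label{sec:herman}

Fix $\delta$ with $0<|\delta|<1$. Fix also a \emph{Diophantine} angle $\theta\in\R$, meaning that $|e^{ik\theta}-1|^{-1}$ grows at most polynomially in $k\geq1$. The disk occurs in Theorem \ref{thm:henon} whenever $f(0)=0$ and $f'(0)=e^{i\theta}+\delta e^{-i\theta}$, because Siegel's theorem then linearizes the H\'enon map at the origin. We show that the annulus occurs as well.

\begin{thm}\label{thm:herman}
There is a transcendental entire function $f$ such that $F(z,w)=(f(z)-\delta w,z)$ has a Fatou component of period $7$ on which $F^7$ is conjugate to
$$
A\times\C\ni(t,w)\mapsto(e^{i\theta}t,\delta^7e^{-i\theta}w),
$$
where $A$ is an annulus. There is also a polynomial $f$ with this property.
\end{thm}

We first write down an invariant circle for a map whose function $f$ is only defined near two disks and five arcs. We then approximate $f$ by an entire function and recover the circle by a KAM argument.

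\subsection{A model on disks and arcs}

Let $\T=\R/2\pi\Z$. A function $x$ on $\T$ is \emph{symmetric about $d$} if $x(2d-s)=x(s)$. It is an \emph{arc with axis $d$} if $x(s)=P(\cos(s-d))$, where the polynomial $P$ is injective and has no critical point on $[-1,1]$. In that case $P$ is biholomorphic near $[-1,1]$. So every trigonometric polynomial which is symmetric about $d$, being a polynomial in $\cos(s-d)$, can be written as $p\circ x$ with $p$ holomorphic near the Jordan arc $x(\T)$.

For $\kappa\in\C$ and real $d$ with $\sin2d\ne0$, define
\begin{gather*}
\zeta(s)=\sin s+i\sin2s,\qquad V_\kappa(s)=\zeta(s)^2+(\kappa+i)\cos3s,\\
Z_d(s)=\frac{\cos(s-d)}{\sin d}+i\,\frac{\cos2(s-d)}{\sin2d}=\zeta(s)+\cot d\,\cos s+i\cot2d\,\cos2s.
\end{gather*}
The real part of $Z_d$ shows that it is an arc with axis $d$. Note that $Z_d-\zeta$ is even.

\begin{lemma}\label{lem:kappa}
For every $c\in\C^*$ there are $\kappa,\kappa'$ with $\kappa+i=c(\kappa'+i)$ such that $V_\kappa$ and $V_{\kappa'}$ are arcs with axis $0$.
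\end{lemma}
\begin{proof}
We have $V_\kappa(s)=P(\cos s)$, where
$$
P(y)=(1-5y^2+4y^4)+iy+\kappa(4y^3-3y).
$$
Each difference quotient or derivative of $P$ on $[-1,1]$ has the form $\sigma+i+\kappa\tau$, with $\sigma,\tau$ real and $|\sigma|\le6$. This cannot vanish if $\kappa$ is real, or if $|\Re\kappa|>6|\Im\kappa|$. If $c\notin\R$ take $\kappa'=(1-\Re c)/\Im c$, which makes $\kappa$ real as well. If $c\in\R$ take $\kappa'$ real and large.
\end{proof}

Apply the lemma with $c=\delta^7$, and let $d=-(\theta+\mu)/2$, where $\mu$ is a small real parameter. Define $x_j$ for $j\in\Z$ by $x_{j+7}(s)=x_j(s-2d)$ and
$$
(x_0,\dots,x_6)=\big(\zeta,\ \zeta+V_\kappa,\ V_\kappa,\ Z_{\pi/3},\ V_{\kappa'},\ Z_d,\ V_{\kappa'}(\cdot-2d)\big).
$$
The functions $x_2,\dots,x_6$ are arcs with axes $0,\pi/3,0,d,2d$ respectively. We have
\begin{align*}
x_2+x_0&=x_1,\\
x_3-x_1&=(Z_{\pi/3}-\zeta)-V_\kappa,&&\text{symmetric about }0,\\
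x_4-x_2&=(\kappa'-\kappa)\cos3s,&&\text{symmetric about }\pi/3,\\
x_5-x_3&=Z_d-Z_{\pi/3},&&\text{symmetric about }0,\\
x_6+x_4&=V_{\kappa'}(2d-s)+V_{\kappa'}(s),&&\text{symmetric about }d,\\
x_7+x_5&=(Z_d-\zeta)(2d-s),&&\text{symmetric about }2d,\\
x_8-cx_6&=x_7+(1-c)x_7^2.
\end{align*}
Thus for $1\le j\le7$,
$$
x_{j+1}+\delta_jx_{j-1}=p_j(x_j),\qquad(\delta_1,\dots,\delta_7)=(1,-1,-1,-1,1,1,-c).
$$
For $\mu=0$ the function $p_j$ is holomorphic near a compact set $K_j\supset x_j(\T)$, which is a disk for $j=1,7$ and an arc otherwise. Each $p_j$ has the form $Q\circ P^{-1}$, where $P$ and $Q$ are polynomials with coefficients holomorphic in $\mu$. So $p_j$ is holomorphic in $(z,\mu)$ near $K_j\times\{0\}$.

We now merge these seven relations into one. Since $\delta_1\cdots\delta_7=\delta^7$ and $7$ is odd, there is a $7$-periodic sequence $a_j\in\C^*$ with $\delta_ja_{j+1}=\delta a_{j-1}$. Choose a $7$-periodic sequence $b_j$ such that the sets $K_j'=a_jK_j+b_j$, $1\le j\le7$, are pairwise disjoint. Put $z_j=a_jx_j+b_j$ and
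$$
f_\mu(z)=a_{j+1}\,p_j\Big(\frac{z-b_j}{a_j}\Big)+b_{j+1}+\delta b_{j-1}\qquad\text{for $z$ near }K_j'.
$$
Then $z_{j+1}+\delta z_{j-1}=f_\mu(z_j)$. The curve $\gamma=(z_1,z_0)$ does not depend on $\mu$. The seventh iterate $G_\mu$ of $(z,w)\mapsto(f_\mu(z)-\delta w,z)$ is defined near $\gamma(\T)$, and
\begin{equation}\label{eq:model}
G_\mu(\gamma(s))=\gamma(s+\theta+\mu).
\end{equation}
Note also that $z_0'=a_0(\cos s+2i\cos2s)$ has no zero on $\T$.

\subsection{Persistence of the circle}

The next lemma is an instance of the KAM scheme of Calleja, Celletti and de la Llave \cite{CCL}; see \cite{Kr,GY} for related results on Herman rings. We give the proof in the form needed here. Write $u^+(s)=u(s+\theta)$.

\begin{lemma}\label{lem:KAM}
Let $W$ be a small neighborhood of $\{0\}\times\gamma(\T)$ in $\C\times\C^2$, and let $\epsilon>0$. Suppose that $(\mu,p)\mapsto\widetilde G_\mu(p)$ is holomorphic and sufficiently close to $G_\mu(p)$, uniformly on $W$, and that $\det d\widetilde G_\mu\equiv c$. Then there are $\mu\in\C$ with $|\mu|<\epsilon$ and a real analytic map $u\colon\T\to\C^2$ with $\|u-\gamma\|_\T<\epsilon$ such that $\widetilde G_\mu\circ u=u^+$.
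\end{lemma}
\begin{proof}
Let $\|\cdot\|_\sigma$ be the supremum norm on the strip $|\Im s|\le\sigma$. Choose $\sigma_0\in(0,1)$ such that $z_0'\ne0$ and $(0,\gamma)\in W$ on $|\Im s|\leq\sigma_0$. Let $\sigma_0/2\le\sigma\le\sigma_0$. Suppose that $u=(u_1,u_2)$ is holomorphic and periodic on $|\Im s|\le\sigma$, and that $(\mu,u)$ lies in a small fixed $C^1$-neighborhood of $(0,\gamma)$ there. The constants below are uniform in these data and in $\widetilde G$. Put
$$
E=\widetilde G_\mu\circ u-u^+,\qquad M=\begin{pmatrix}u_1'&-1/u_2'\\u_2'&0\end{pmatrix}.
$$
Since $d\widetilde G_\mu(u)u'=(u')^++E'$, $\det M=1$ and $\det d\widetilde G_\mu=c$, we have pointwise
$$
(M^+)^{-1}\,d\widetilde G_\mu(u)\,M=\begin{pmatrix}1&b\\0&c\end{pmatrix}+O(\|E'\|),
$$
where $b$ is the upper right entry of the left side, a bounded holomorphic function. Let $e=(M^+)^{-1}E$ and $v=(M^+)^{-1}\partial_\mu\widetilde G_\mu(u)$. By \eqref{eq:model}, $v$ is close to $(1,0)$. We solve
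$$
\xi_1^+-\xi_1=e_1+\nu v_1+b\xi_2,\qquad\xi_2^+-c\xi_2=e_2+\nu v_2
$$
for $\nu\in\C$ and $\xi=(\xi_1,\xi_2)$. As $|c|<1$, the second equation is solved by a geometric series, and $\xi_2$ is an affine function of $\nu$ with small slope. So there is a unique $\nu$ for which the right side of the first equation has mean zero, and $|\nu|+\|\xi_2\|_\sigma\le C\|E\|_\sigma$. The first equation is then solved by a Fourier series with mean zero. The Diophantine condition and the Cauchy estimates give $q\ge1$ such that, for $0<\eta<\sigma$,
$$
|\nu|+\|M\xi\|_{\sigma-\eta}+\|(M\xi)'\|_{\sigma-\eta}\le C\eta^{-q}\|E\|_\sigma.
$$

Replace $(\mu,u)$ by $(\mu+\nu,u+M\xi)$. The linear terms of the new error $\widehat E$ cancel up to $O(\|E'\|\|\xi\|)$. Hence, provided that the correction is small,
$$
\|\widehat E\|_{\sigma-\eta}\le C\eta^{-2q}\|E\|_\sigma^2.
$$
We start from $(0,\gamma)$, and use $\eta=2^{-l-2}\sigma_0$ at step $l\geq 0$. The initial error is as small as we please. So the errors decrease super-exponentially, and the sum of all corrections is as small as we please in the $C^1$-norm. The iteration thus remains in the fixed neighborhood, and it converges on $|\Im s|\le\sigma_0/2$.
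\end{proof}

\subsection{The Fatou component}

\begin{proof}[Proof of Theorem \ref{thm:herman}]
The set $\bigcup K_j'$ is a disjoint union of disks and arcs, so it has connected complement. By the Oka--Weil theorem, $f_\mu(z)$ is a uniform limit of polynomials in $(z,\mu)$ on a neighborhood of $\bigcup K_j'\times\{0\}$. Close approximants are not affine in $z$, because $p_7$ is not. Adding a small multiple of $e^z$ makes them transcendental. In either case Lemma \ref{lem:KAM} applies to the seventh iterates of the corresponding H\'enon maps. We obtain a H\'enon map $F$ with Jacobian $\delta$, and an analytic curve $u$ close to $\gamma$, such that
$$
F^7(u(s))=u(s+\theta).
$$
The zero set of $u'$ is invariant under translation by $\theta$, so $u$ is an immersion.

We apply Lemma \ref{lem:normal} to $F^7$ with $P=\T$, $r=1$ and $\varphi_s(t)=u(s+\eta t)$, for a small $\eta>0$. Since $\delta^{7k}\to0$, the curve $u(\T)$ lies in a component $\Omega$ of $U$. The set $U$ is the same for $F$ and $F^7$, and $\Omega$ is invariant and recurrent for $F^7$. The points of $u(\T)$ are recurrent and hence lie in $\Sigma$. So we are in case (2) of Theorem \ref{thm:henon}.

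Let $h\colon A\to\Sigma$ be a biholomorphism with $F^7(h(t))=h(\lambda t)$. The function $t(s)=h^{-1}(u(s))$ satisfies $t(s+\theta)=\lambda t(s)$. Comparing Fourier coefficients gives $t(s)=t_0e^{ims}$ and $\lambda=e^{im\theta}$ for some $m\in\Z$. The second coordinate of $u(s)=h(t_0e^{ims})$ is close to $a_0\zeta+b_0$, so its coefficients of $e^{is}$ and $e^{-is}$ are both nonzero. It follows that $m=\pm1$, and that the Laurent series of $h$ has a nonzero term in $t^{-1}$. Hence $A$ is an annulus. After inverting $A$ if necessary, we have $\lambda=e^{i\theta}$.

Finally, the period of $\Omega$ under $F$ is $1$ or $7$. If it were $1$, then $F$ would act on $\Sigma$ as a rotation and would preserve the circle $u(\T)$. But the first coordinates of $u(\T)$ and $F(u(\T))$ lie close to the disjoint sets $K_1'$ and $K_2'$.
\end{proof}

\end{document}
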